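# Degree formulas, minimal models, and the canonical dimension of Severi–Brauer varieties of composite index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colliot-Thélène, Karpenko and Merkurjev conjectured a formula for the canonical dimension of a Severi–Brauer variety. It was known for prime power index and for index 6. In characteristic zero we prove it for all algebras of squarefree index 2p, 3p or 6p, with p prime. We also compute the canonical dimension of PGLₙ for n = 2q, 3q, 6q, where q is a prime power coprime to the first factor. Whenever n is not a prime power, we show that this canonical dimension exceeds every canonical p-dimension. The proof carries the divisibility of Euler characteristics by one prime through the minimal model program, and then uses vanishing theorems to detect the other primes.

## 1. Introduction

All fields have characteristic zero. The *canonical dimension* cd X of a smooth projective variety X over k is the least dimension of the image of a rational map X ⇢ X [KM, Cor. 4.6]. Degree formulas, such as those of Rost and Voevodsky discussed by Borghesi [Bo], bound it from below using the divisibility of characteristic numbers by a prime p. They see one prime at a time. The basic problem that requires several primes at once is the following.

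Write n = q₁⋯q_r with the qᵢ powers of distinct primes, and put

$$s(n)=\sum_i (q_i-1).$$

Let A be a central simple algebra of index n. Its Severi–Brauer variety SB(A) has the same splitting fields as the product of the Severi–Brauer varieties of its primary division components. Hence cd SB(A) ≤ s(n).

**Conjecture** (Colliot-Thélène, Karpenko, Merkurjev [CKM, §1]). cd SB(A) = s(n).

### Previous results

For prime powers n the conjecture follows from Karpenko's incompressibility theorem ([Ka]; see [BR, Thm. 11.4]). For n = 6 it was proved in [CKM], using the classification of rational surfaces.

To my knowledge no other case was known; see [BRV, §4]. For every other n the best lower bound was max(qᵢ − 1), the largest of the canonical p-dimensions. The conjecture, or an extension of it, is a hypothesis in computations of essential dimension for vector bundles on curves [BDH], quiver representations [Sc] and finite groups [Lö].

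### New results

Let 𝒩 be the set of integers mq with m ∈ {2, 3, 6} and q a prime power coprime to m.

**Theorem 1.** *Let A have period and index both equal to n.*

1. *If n ∈ 𝒩, then cd SB(A) = s(n).*
2. *If n has at least two prime factors, then cd SB(A) > max(qᵢ − 1).*

Period equals index for every algebra of squarefree index, for every algebra over a local field or a number field, and for the generic algebra of degree n. In particular the conjecture holds for all algebras of index 10, 14, 15, 21, 22, 26, 30, ….

Theorem 1 follows from a statement about all rationally connected varieties. An *RC variety* will mean a smooth, projective, geometrically integral and geometrically rationally connected variety. Its *Amitsur group* is

$$\operatorname{Am}(Y)=\ker\big(\operatorname{Br}k\to \operatorname{Br}k(Y)\big).$$

For m = ∏ ℓ^{b_ℓ} put w(m) = Σ b_ℓ(ℓ − 1). Put c_p = 3 for odd primes p, and c₂ = 2.

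**Theorem 2.** *Let Y be an RC variety and p a prime. Suppose that Am(Y) contains ⊕ᵢ ℤ/p^{aᵢ}, and also a subgroup of order m prime to p. Then*

$$\dim Y\ \ge\ \operatorname{cd}Y\ \ge\ \sum_i (p^{a_i}-1)+\min\{w(m),\,c_p\}.$$

Let Hₙ be the Heisenberg group of upper unitriangular 3×3 matrices over ℤ/n, and let ed denote essential dimension.

**Corollary 3.** *For n ∈ 𝒩,*

$$\operatorname{cd}\mathrm{PGL}_n=s(n),\qquad \operatorname{ed}_{\mathbb C}H_n=\operatorname{ed}_{\mathbb Q(\zeta_n)}(\mathbb Z/n^2)=s(n)+1 .$$

*For every n with at least two prime factors, each of these three invariants is strictly larger than all of its p-local versions.*

The conjecture is not proved here in full. For example, cd PGLₙ is now determined for all n ≤ 34 except 20 and 28, where Theorem 2 determines it to within one.

### Method

We measure the largest codimension δ in which Y has a subvariety with Euler characteristic prime to p. This is a form of the Esnault–Levine–Wittenberg indices [ELW], [Ko], which encode the degree formula for χ(𝒪) [Za].

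The p-part of Am(Y) bounds δ from above. We show that the prime-to-p part bounds δ from below. For a smooth Fano variety of Picard number one, this follows from the divisibility of the canonical class, as in [CKM, §5], together with the Hilbert polynomial argument of Kobayashi and Ochiai.

The minimal model program produces singular Fano varieties, and on these that argument fails in general. The main new step is Proposition 6. It says that when δ is small, the non-Cartier loci contribute nothing modulo p, however large dim Y is.

## 2. Conventions and quoted results

Varieties are integral, and subvarieties are closed. Unless another field is indicated, χ is computed over k. We use resolution of singularities and the basic facts on terminal singularities and extremal contractions in [KoM], together with the following results.

**Minimal model program** ([BCHM]; see [Pr], [LM] for non-closed fields). An *MMP step* is a K-negative extremal divisorial contraction or flip, defined over k. MMP steps preserve the class of projective ℚ-factorial terminal varieties.

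- From an RC variety of positive dimension, finitely many steps lead to a Mori fibre space Z → S.
- If Y is smooth and Y → T is a birational morphism of projective varieties, finitely many steps over T lead to a variety whose canonical class is nef over T.

**Kawamata–Viehweg vanishing** [KMM, §1-2]. Let h: V → T be projective and (V, Δ) klt. Let M be a ℚ-Cartier Weil divisor such that M − K_V − Δ is h-nef and h-big. Then Rⁱh_*𝒪(M) = 0 for i > 0.

**Rational connectedness.** A resolution of a geometrically integral terminal Fano variety is RC [Zh]. An RC variety has χ(𝒪) = 1, and its geometric Picard group is finitely generated.

**The Amitsur group.** For an RC variety Y, the Hochschild–Serre spectral sequence gives an exact sequence (see [CKM, Prop. 5.1])

$$0\to\operatorname{Pic}Y\to(\operatorname{Pic}Y_{\bar k})^{\rm Gal}\xrightarrow{\ \partial\ }\operatorname{Am}(Y)\to0. \tag{1}$$

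In particular Am(Y) is finite. Let Z be a normal projective variety birational to Y. The same spectral sequence on the smooth locus of Z gives

$$0\to\operatorname{Cl}Z\to(\operatorname{Cl}Z_{\bar k})^{\rm Gal}\to\operatorname{Am}(Y)\to0. \tag{2}$$

## 3. Negligible subsets

Fix a prime p. All congruences are modulo p.

A closed subset T of a projective variety is *negligible* if χ(ℱ) ≡ 0 for every coherent sheaf ℱ supported on T. The following properties are standard consequences of dévissage, the Leray spectral sequence, and the localization sequence for the Grothendieck group G₀; compare [Ko].

- **(N1)** T is negligible if and only if χ(𝒪_{T′}) ≡ 0 for all subvarieties T′ ⊂ T. Hence finite unions of negligible sets are negligible.
- **(N2)** The preimage of a negligible set under a morphism of projective varieties is negligible.
- **(N3)** Two classes in G₀ that agree outside a negligible set have congruent Euler characteristics.
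- **(N4)** Let S be a projective variety with generic point η, all of whose proper closed subsets are negligible. If ℱ is a coherent sheaf on a projective S-scheme, then χ(ℱ) ≡ χ_{k(S)}(ℱ_η)·χ(𝒪_S).
- **(N5)** For a line bundle L, multiplication by [L] − 1 takes the class of a sheaf of dimension ≤ e to a combination of classes of sheaves of dimension < e.

For an RC variety Y, let **δ(Y)** be the largest codimension of a non-negligible subvariety. Since χ(𝒪_Y) = 1, we have δ(Y) ≥ 0.

**Lemma 4.** *If Am(Y) contains ⊕ᵢ ℤ/p^{aᵢ}, then δ(Y) ≤ dim Y − Σ(p^{aᵢ} − 1).*

*Proof.* Let T ⊂ Y be a subvariety and L a Galois-invariant line bundle class on Y_{k̄}. Over a finite Galois extension, choose isomorphisms σ*L ≅ L. Their failure to form a descent datum is a scalar 2-cocycle representing ∂L. Taking determinants on Hʲ(T_{k̄}, L) shows that hʲ(T_{k̄}, L)·∂L = 0. So the order of ∂L divides χ(T_{k̄}, L).

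By (1), choose Lᵢ such that ∂Lᵢ generates the i-th summand. The polynomial

$$P(j_1,j_2,\dots)=\chi\big(T_{\bar k},\textstyle\bigotimes_i L_i^{j_i}\big)$$

has degree at most dim T. It is divisible by p at every nonzero point of the box 0 ≤ jᵢ < p^{aᵢ}.

Suppose dim T < Σ(p^{aᵢ} − 1). Taking p^{aᵢ} − 1 finite differences in the variable jᵢ, for every i, then kills P. This expresses P(0) as an integral combination of the other values of P on the box. Hence χ(𝒪_T) = P(0) ≡ 0. ∎

**Lemma 5.**

1. *Let Y → S be a surjective morphism of RC varieties whose generic fibre F is an RC variety over k(S). Then δ(Y) ≥ δ(S) + δ(F).*
2. *δ is a birational invariant of RC varieties.*
3. *If k′/k is finite of degree prime to p, then δ(Y_{k′}) ≤ δ(Y).*

*Proof.* (1) Put a = δ(S) and b = δ(F). Choose a subvariety Γ ⊂ F of codimension b with χ_{k(S)}(𝒪_Γ) ≢ 0. Its closure in Y is flat over a dense open set U ⊂ S.

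Subsets of S of codimension greater than a are negligible. Therefore T ↦ χ(𝒪_T) defines a nonzero homomorphism CHᵃ(S) → 𝔽_p [Fu, Ex. 15.1.5]. By Chow's moving lemma there is a subvariety T of codimension a that meets U and has χ(𝒪_T) ≢ 0.

Take the fibre of the closure of Γ over the generic point of T, and let Γ′ be its scheme-theoretic closure in Y. Then Γ′ has codimension a + b. By flatness and (N4),

$$\chi(\mathcal O_{\Gamma'})\equiv\chi_{k(S)}(\mathcal O_\Gamma)\,\chi(\mathcal O_T)\not\equiv0 .$$

(2) It suffices to treat a birational morphism Y′ → Y. Part (1) gives δ(Y′) ≥ δ(Y), and (N2) gives the reverse inequality.

(3) Pushing a sheaf forward to Y preserves its dimension and multiplies its Euler characteristic by [k′:k]. ∎

## 4. Non-Cartier loci along the minimal model program

For a Weil divisor D on a normal variety, let NC(D) be the closed set where D is not Cartier.

**Proposition 6.** *Let Y be an RC variety with δ(Y) < c_p, and let Z be obtained from Y by finitely many MMP steps. Then Z has the following property:*

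> **(C)** *NC(D) is negligible for every Weil divisor D.*

*Proof.* The smooth variety Y satisfies (C). Suppose that Z satisfies (C), and let f: Z → W be a K-negative extremal birational contraction. It suffices to show that W satisfies (C). Indeed, if f is small with flip f⁺: Z⁺ → W, then NC(D) lies in the preimage of NC(f⁺_*D) for every Weil divisor D on Z⁺. So Z⁺ then satisfies (C) by (N2).

Assume that NC(D′) is not negligible for some Weil divisor D′ on W. Choose a minimal subvariety S ⊂ NC(D′) with χ(𝒪_S) ≢ 0. Its proper closed subsets are negligible. Let η be its generic point and κ = k(S). Since W is normal, S has codimension at least two.

The map f is not an isomorphism over η. Otherwise the strict transform of S would lie in the non-Cartier locus of the strict transform of D′, and it would be non-negligible by (N4). By Zariski's main theorem, every irreducible component of the fibre Z_η therefore has positive dimension.

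**Step 1. A divisor over S.**

Choose a projective resolution π: V → Z, with g = fπ, that has the following properties.

- The ideal of S pulls back to 𝒪(−G₀) for an effective divisor G₀. Thus −G₀ is g-nef.
- There is an effective ℚ-divisor G₁ with −G₁ g-ample.
- G₀, G₁ and all π-exceptional divisors are supported on a simple normal crossing divisor Σ.

A divisor G₁ exists because g is birational. It persists under a further blow-up with smooth centre: add a small multiple of the new exceptional divisor to its pullback. By Lemma 5, δ(V) = δ(Y) ≤ 2.

Choose K_V with π_*K_V = K_Z and put R = K_V − π*K_Z. Since Z is terminal, R is effective and its support is the union of the π-exceptional divisors. Let U be an open neighbourhood of η that avoids the image of every component of Σ whose image does not contain η.

Let E be a component of Σ with g(E) = S, and let Θ be an effective ℚ-divisor supported on Σ. Call (E, Θ) *admissible* if:

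- −Θ is g-nef, and is big on the generic fibre E_η;
- over U, the coefficient of R − Θ is −1 along E and greater than −1 along every other prime divisor.

There is an admissible pair with −Θ g-ample, by the tie-breaking argument of Kawamata and Shokurov. Put G = G₀ + εG₁. Among the components Eᵢ of G that meet g⁻¹(U), consider the minimum λ of

$$\frac{1+\operatorname{mult}_{E_i}R}{\operatorname{mult}_{E_i}G}.$$

For small rational ε > 0 it is attained only at components of G₀, and these map onto S. Slightly increase the coefficient in G of one minimizing component E, so that E becomes the only one. Then Θ = λG, with the new G and λ, is as required.

**Step 2. A function on divisors.**

Let (E, Θ) be any admissible pair. For a Weil divisor D on Z put

$$N(D)=\pi^*(D-K_Z)-\Theta,\qquad M(D)=K_V+E+\lceil N(D)\rceil=E+\lceil R+\pi^*D-\Theta\rceil ,$$

$$\varphi(D)=\chi_\kappa\big(E_\eta,\mathcal O(M(D))\big)\in\mathbb F_p .$$

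By (N4),

$$\chi\big(\mathcal O_E(M(D))\big)\equiv\varphi(D)\,\chi(\mathcal O_S). \tag{3}$$

Put B = M(0). Over U, the divisor B is effective and π-exceptional, and it does not contain E. Outside π⁻¹NC(D) we have M(D) = B + π*D.

Call D *good* if π*D has integral coefficient along E, and N(D) is g-nef and big on E_η. For good D, the fractional part of N(D) is supported on Σ − E. Vanishing on E_η gives Hⁱ(E_η, M(D)) = 0 for i > 0. Vanishing for the birational morphism g gives R¹g_*𝒪(M(D) − E) = 0. Hence, for good D,

$$\varphi(D)\equiv\dim_\kappa\big(g_*\mathcal O(M(D))\,/\,g_*\mathcal O(M(D)-E)\big)_\eta . \tag{4}$$

We establish four properties of φ.

**(a)** *φ(0) = 1.*

The zero divisor is good. For D = 0, the two stalks in (4) are 𝒪_{W,η} and its maximal ideal.

**(b)** *For every Weil divisor D on Z, the coefficient of π\*D along E is an integer.*

By (a) and (3), E is not negligible, so π(E) is not negligible. By (C), D is Cartier at the generic point of π(E).

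**(c)** *The function φ − 1 is additive. If δ(Y) ≤ 1, it is zero.*

Put Lᵢ = 𝒪(M(Dᵢ) − B) for i = 1, 2. The line bundles 𝒪(M(D₁ + D₂)) and 𝒪(B) ⊗ L₁ ⊗ L₂ agree outside the preimage of NC(D₁) ∪ NC(D₂), which is negligible. By (N5), the class

$$[\mathcal O_E(B)]\,([L_1]-1)\,([L_2]-1)$$

is supported in codimension at least three on V. So its Euler characteristic is divisible by p. By (3) and (N3),

$$\varphi(D_1+D_2)-\varphi(D_1)-\varphi(D_2)+\varphi(0)=0 .$$

If δ(Y) ≤ 1, the same argument with the single factor [L₁] − 1 gives φ(D₁) = φ(0).

**(d)** *Let D be good. Suppose that every divisor which is linearly equivalent to D, and effective over a neighbourhood of η, contains π(E) in its support. Then φ(D) = 0.*

Let the nonzero rational function t be a section of 𝒪(M(D)) over a neighbourhood of η. Since π_*M(D) = D over U, the divisor D_t = div_Z(t) + D is effective over a neighbourhood of η. The coefficient of E in div_V(t) + M(D) equals its coefficient in π*D_t, which is positive by hypothesis. So t is a section of 𝒪(M(D) − E), and the quotient in (4) vanishes.

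**Step 3. The canonical divisor.**

In this step and the next, take an admissible pair with −Θ g-ample. Since N(K_Z) = −Θ, the divisor K_Z is good by (b).

The divisor −K_Z is ample on each component of Z_η, and these components have positive dimension. So a canonical divisor that is effective over a neighbourhood of η contains all of Z_η, and hence contains π(E). By (d),

$$\varphi(K_Z)=0. \tag{5}$$

If δ(Y) ≤ 1, this contradicts (c). From now on we may therefore assume that δ(Y) = 2, so that **p is odd**.

**Step 4. E is not π-exceptional.**

Suppose it is. Then a = mult_E R is positive, and mult_E Θ = a + 1. Put

$$\Theta'=\tfrac{a}{a+1}\,\Theta,\qquad B'=E+\lceil R-\Theta'\rceil=K_V+E+\lceil-\pi^*K_Z-\Theta'\rceil .$$

Over U, both B′ − E and B′ are effective and π-exceptional. So π_*𝒪(B′ − E) = π_*𝒪(B′) = 𝒪_Z there.

The ℚ-divisor −π*K_Z − Θ′ is π-ample and has integral coefficient along E. Vanishing on V gives R¹π_*𝒪(B′ − E) = 0. Vanishing on E gives Rⁱπ_*𝒪_E(B′) = 0 for i > 0. Thus Rπ_*𝒪_E(B′) = 0 over U.

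Let L = 𝒪(M(K_Z) − B). Away from NC(K_Z), this is the pullback of a line bundle on Z. Therefore both Rπ_*𝒪_E(B′) and Rπ_*(𝒪_E(B′) ⊗ L) are supported on the negligible set f⁻¹(S ∖ U) ∪ NC(K_Z). It follows that

$$\chi\big([\mathcal O_E(B')]([L]-1)\big)\equiv0 .$$

By (N5), the class ([𝒪_E(B)] − [𝒪_E(B′)])([L] − 1) is supported in codimension at least three. Hence χ([𝒪_E(B)]([L] − 1)) ≡ 0 as well. By (3), this says φ(K_Z) = φ(0), contradicting (a) and (5).

**Step 5. The divisorial case.**

By Step 4, E_Z = π(E) is a divisor, and it maps onto S. So f is the divisorial contraction of E_Z. In particular W is ℚ-factorial, −E_Z is f-ample, and K_Z = f*K_W + bE_Z with b > 0.

The pair (E, π*E_Z) is also admissible. Its first condition holds because −E_Z is f-ample. For the second, note that −(Θ − π*E_Z) is π-nef and π_*Θ ≥ E_Z. The negativity lemma [KoM, Lemma 3.39] gives Θ ≥ π*E_Z, with equality of coefficients along E.

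Now let φ be the function attached to this new pair. Consider an integral divisor

$$D=f^*D''+xE_Z,\qquad 0\le x\le1,$$

where D″ is a Weil divisor on W. Then N(D) is numerically equivalent over W to −(1 + b − x)π*E_Z, so D is good.

Let D_t be linearly equivalent to D and effective over a neighbourhood of η. Then D_t = f*(f_*D_t) + xE_Z, where f_*D_t is linearly equivalent to D″ and effective near η. If x > 0, then D_t contains E_Z. If D″ is not Cartier at η, then f_*D_t passes through η, and again D_t contains E_Z. In both cases φ(D) = 0 by (d).

Apply this to E_Z, to D₊ = ⌈f*D′⌉ and to D₋ = ⌈−f*D′⌉. The additive function φ − 1 takes the value −1 on all three. But D₊ + D₋ is either 0 or E_Z. So −2 = 0 or −2 = −1 in 𝔽_p. Both are impossible, because p is odd. ∎

The proposition does not extend to δ = 3. The threefold ℙ(1,1,1,2) is one MMP step from a smooth variety, and it has a non-factorial rational point. This is the source of the cutoff in Theorem 2.

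## 5. Proof of Theorem 2

For an RC variety Y, let m(Y) be the prime-to-p part of the order of Am(Y).

**Proposition 7.** *Let Y be an RC variety birational to a ℚ-factorial terminal Fano variety Z of Picard number one. If δ(Y) < c_p, then δ(Y) ≥ m(Y) − 1.*

*Proof.* Write δ = δ(Y) and m = m(Y). In (2), let P be the preimage of the prime-to-p part of Am(Y). Then K_Z ∈ Cl Z ⊂ P and [P : Cl Z] = m. The group P is finitely generated of rank one. Its elements are ℚ-Cartier and numerically proportional to K_Z.

Choose a finite Galois extension that splits Am(Y), and let k′ be the fixed field of a Sylow p-subgroup of its Galois group. Then [k′:k] is prime to p, and k′ splits the prime-to-p part of Am(Y). By (2) over k′, we have P ⊂ Cl Z_{k′}.

Run the MMP over Z_{k′}, starting from a resolution. Since Z_{k′} is terminal, the negativity lemma shows that the result h: Z′ → Z_{k′} is small. Thus −K_{Z′} is nef and big, and h*D is an integral divisor class for every D ∈ P. By Lemma 5 and Proposition 6, Z′ satisfies (C) over k′. Define

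$$\psi(D)=\chi_{k'}\big(Z',\mathcal O(h^*D)\big)\in\mathbb F_p\qquad(D\in P).$$

Suppose D is numerically equivalent to tK_Z with 0 ≤ t < 1. By vanishing, the Euler characteristic then equals h⁰. Therefore

$$\psi(0)=1,\qquad \psi(D)=0\ \text{ for every such }D\ne0. \tag{6}$$

Next let D ∈ P be arbitrary. Take a resolution π: V → Z′ and put L = 𝒪(⌊π*h*D⌋). Terminal singularities are rational, so Rπ_*Lʲ agrees with 𝒪(jh*D) outside the negligible set NC(h*D). Hence ψ(jD) ≡ χ_{k′}(V, Lʲ). Since δ(V) ≤ δ, property (N5) gives:

$$\text{the }(\delta+1)\text{-st finite difference of } j\mapsto\psi(jD)\text{ is zero.} \tag{7}$$

Over 𝔽_p, the pᵉ-th power of the difference operator is the shift by pᵉ minus the identity. So (7) makes j ↦ ψ(jD) periodic with period a power of p. If D ≠ 0 had finite order prime to p, this function would be constant, contradicting (6).

Thus P = ℤH ⊕ T, with H ample and T a finite p-group. Write −K_Z = rH + τ with r > 0 and τ ∈ T. Then m divides [P : ℤK_Z] = r|T|, so m divides r.

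By (6), the values ψ(jH) for j = 0, −1, …, −(r − 1) are 1, 0, …, 0. So the (r − 1)-st finite difference of j ↦ ψ(jH) is not zero. By (7), δ ≥ r − 1 ≥ m − 1. ∎

**Theorem 8.** *Every RC variety Y satisfies δ(Y) ≥ min{w(m(Y)), c_p}.*

*Proof.* We use induction on dim Y, over all fields of characteristic zero at once. Dimension zero is trivial. Otherwise, run the MMP to obtain a Mori fibre space Z → S.

If S is a point, apply Proposition 7 and the inequality w(m) ≤ m − 1.

If dim S > 0, replace Y and S by smooth projective birational models for which Y → S is a morphism. The base S and the generic fibre F are RC varieties of smaller dimension. The exact sequence

$$0\to\operatorname{Am}(S)\to\operatorname{Am}(Y)\to\operatorname{Am}(F)$$

shows that m(Y) divides m(S)m(F). Hence w(m(Y)) ≤ w(m(S)) + w(m(F)). By Lemma 5 and induction,

$$\delta(Y)\ \ge\ \min\{w(m(S)),c_p\}+\min\{w(m(F)),c_p\}\ \ge\ \min\{w(m(Y)),c_p\}.\qquad∎$$

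*Proof of Theorem 2.* Lemma 4 and Theorem 8 give the stated lower bound for dim Y.

Now let Y₀ ⊂ Y be the closure of the image of a rational self-map of Y, and let Y₁ be a resolution of Y₀. Since Y dominates Y₁, the variety Y₁ is RC.

A class in Am(Y) vanishes in Br Y, because Br Y injects into Br k(Y). Pulling back along Y₁ → Y shows that Am(Y) ⊂ Am(Y₁). So the lower bound also applies to dim Y₁ = dim Y₀, and hence to cd Y. ∎

## 6. Proofs of the applications

*Proof of Theorem 1.* The group Am(SB(A)) contains the class of A, which has order n. Write n = qm with q a power of p and m prime to p. Theorem 2 gives

$$q-1+\min\{w(m),c_p\}\ \le\ \operatorname{cd}\operatorname{SB}(A)\ \le\ s(n)=q-1+s(m).$$

For m = 2, 3, 6 we have w(m) = s(m) = 1, 2, 3 respectively. When m = 6 the prime p is odd, so c_p = 3. Thus the two bounds coincide, which proves (1).

For (2), take q to be the largest of the qᵢ and use w(m) ≥ 1. ∎

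*Proof of Corollary 3.* The number cd PGLₙ is the maximum of cd SB(A) over all algebras of degree n over all extension fields [CKM, §1]. It is therefore at most s(n). The symbol algebra (x, y)ₙ over k(ζₙ)(x, y) has period and index n, so Theorem 1 applies to it. The canonical p-dimensions of PGLₙ are at most max(qᵢ − 1) [KM]. This proves both assertions for PGLₙ.

Now let G be Hₙ over k = ℂ, or ℤ/n² over k = ℚ(ζₙ). In each case G has a central subgroup μₙ. A G/μₙ-torsor over an extension K/k has an obstruction class α ∈ Br K to lifting it to a G-torsor. By [BRV, Cor. 3.3 and Thm. 4.1(b)], applied to the gerbe of liftings,

$$\operatorname{ed}_kG\ \ge\ \operatorname{cd}\operatorname{SB}(\alpha)+1. \tag{8}$$

For Hₙ, the Kummer torsor given by x and y over ℂ(x, y) has obstruction ±(x, y)ₙ. For ℤ/n², the Kummer torsor given by t over k(t) has obstruction ±(ζₙ, t)ₙ.

Both classes have period and index n. For the second one, the residue at t = 0 is ζₙ^{±1}. This has order n in k^×/k^{×n}, because [ℚ(ζ_{n²}) : ℚ(ζₙ)] = n.

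By (8) and Theorem 1, ed G ≥ s(n) + 1 when n ∈ 𝒩. Likewise ed G > max qᵢ whenever n has at least two prime factors.

For the upper bounds, write G = G₁ × ⋯ × G_r as the product of its Sylow subgroups. Each Gᵢ has a faithful k-representation Vᵢ of dimension qᵢ. For H_{qᵢ} this is the Schrödinger representation, and for ℤ/qᵢ² it is the field k(ζ_{qᵢ²}). So every essential p-dimension of G is at most max qᵢ.

Finally, let the torus T = {(t₁, …, t_r) : ∏tᵢ = 1} act by scalars on V = ⊕Vᵢ. An element of G that acts trivially on k(V)^T acts by a scalar on each Vᵢ, and these scalars have product one. Their orders are pairwise coprime, so the element is trivial. Thus G acts faithfully on the subfield k(V)^T of k(V), and

$$\operatorname{ed}_kG\ \le\ \operatorname{trdeg}_k k(V)^T=\sum q_i-(r-1)=s(n)+1.\qquad∎$$
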